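\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Pt}{\mathcal{P}}
\newcommand{\Sn}{\mathcal{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Qf}{\mathcal{Q}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\epsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

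\title{On the ergodicity of the cubic wave equation\\ with a heat bath on three Fourier modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing cubic Klein--Gordon equation on the circle when friction and thermal noise act only on the Fourier modes $|k|\le K$, for any $K\geq1$. All other modes are undamped. First, we prove that the Gibbs measure is the only invariant probability measure with a finite seventh moment in a H\"older space of exponent $s\in(1/3,1/2)$. No absolute continuity is assumed. Next, we show that the Gibbs measure is mixing. Lastly, we prove that the time-averaged energy of every finite energy solution tends to infinity almost surely. The starting point is a modified Hamiltonian for the difference of two solutions, of the kind that yields Foias--Prodi estimates for weakly damped equations. Without damping it gives no contraction, but it shows that the flow is an isometry up to a trace class error. We turn this into a sharp bound on the information that a stationary solution carries about the noise, and the case of equality identifies the Gibbs measure.
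\end{abstract}

{\noindent\small\textbf{Keywords:} stochastic PDEs, nonlinear wave equation, Gibbs measure, degenerate damping, unique ergodicity, entropy production, energy growth.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is a nonlinear wave equation on the circle $\T=\R/2\pi\mathbb{Z}$ whose lowest Fourier modes are in contact with a heat bath:
\begin{equation}\label{eq:main}
du=p\,dt,\qquad dp+(\Lambda^2u+u^3+\gamma\Pi p)\,dt=\sigma\,dW .
\end{equation}
Here $\Lambda^2=1-\partial_x^2$, the operator $\Pi$ is the projection onto the space $E_K$ of real trigonometric polynomials of degree at most $K$, and $W$ is a standard Brownian motion in $E_K\subset L^2(\T)$. We take $\sigma=\sqrt{2\gamma T}$. The friction $\gamma>0$, the temperature $T=1/\beta>0$ and the integer $K\ge1$ are arbitrary. When $K=1$ the bath acts on the three functions $1,\cos x,\sin x$.

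Without the bath, \eqref{eq:main} is a Hamiltonian system for $z=(u,p)$ with energy
\[
H(z)=\frac12\int_\T\big(p^2+u_x^2+u^2\big)\,dx+G(u),\qquad G(u)=\frac14\int_\T u^4dx .
\]
Let $\mu_0$ be the centered Gaussian measure under which $u$ and $p$ are independent with covariances $T\Lambda^{-2}$ and $T$. The Gibbs measure is the probability measure $\mu\propto e^{-\beta G(u)}\mu_0$, and it is invariant for \eqref{eq:main}.

Statistical mechanics predicts that even a small thermal contact selects $\mu$. For finitely many oscillators this is proved by hypoellipticity. In \eqref{eq:main}, however, infinitely many modes feel neither friction nor noise, and they reach the bath only through the cubic term. To our knowledge it has been open, for this and for other nonlinear Hamiltonian PDEs with a bath on finitely many modes, whether the Gibbs measure is ergodic and whether there are other stationary states. We prove mixing, and we rule out all other stationary states under a moment condition.

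\subsection{Literature Review}

The invariance of $\mu$ under the deterministic flow is classical \cite{MV94}. The work closest to ours in its aims is that of Rey-Bellet and Thomas \cite{RBT05}. Following the model of \cite{EPR99} for oscillator chains, they coupled the cubic wave equation on the circle to heat baths through finitely many auxiliary variables. They constructed global solutions below the energy space and showed that the Gibbs measure is invariant at equal temperatures. Ergodicity and uniqueness are not obtained there. Equation \eqref{eq:main} is the corresponding model with direct Langevin coupling.

The ergodic theorems that we know for nonlinear wave and dispersive equations all rely on damping of the high frequencies. Tolomeo \cite{Tol20} proved unique ergodicity when every mode is attached to the bath. Carlen, Fr\"ohlich and Lebowitz \cite{CFL16} proved relaxation to equilibrium for a Schr\"odinger equation with a bath that weakens at high frequency but acts on all modes. For smooth noise on sufficiently many modes and uniform damping, see \cite{DO05} for the Schr\"odinger equation, \cite{Mar14} for the wave equation and \cite{GHMR21} for KdV. Very recently the noise has been reduced to a few modes, in the spirit of \cite{HM06}. Liu and Lu \cite{LL26} proved a spectral gap for the cubic wave equation in dimensions up to three with finite rank Brownian forcing and strictly positive damping. See \cite{LLS26,CXZ26} for Schr\"odinger equations. In these recent works the linearized flow is a strict contraction plus a compact operator, and the noise compensates for the compact part. For \eqref{eq:main} it is an isometry plus a compact operator, so that this scheme does not apply.

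A different tradition uses relative entropy. Fritz, Funaki and Lebowitz \cite{FFL94} showed that translation invariant stationary states of infinite Hamiltonian lattices with noise at every site are mixtures of Gibbs states, provided that they have finite specific entropy. The main difficulty in our setting is that no such regularity is available. A stationary state of finite energy, for instance, would be singular with respect to $\mu$.

\subsection{Overview of Main Results}

Fix $s\in(1/3,1/2)$ and let $\X=\X^s$ be the closure of the smooth pairs in $C^s(\T)\times C^{s-1}(\T)$. Equation \eqref{eq:main} is globally well posed in $\X$ and defines a Feller semigroup $\Pt_t$ there. The measure $\mu$ is carried by $\X$ and has moments of all orders.

\begin{Thm}[Uniqueness of the invariant measure]\label{thm:unique}
If $\nu$ is an invariant probability measure for \eqref{eq:main} on $\X$ and $\int\|z\|_\X^7\,\nu(dz)<\infty$, then $\nu=\mu$.
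\end{Thm}

The second result concerns the approach to equilibrium.

\begin{Thm}[Mixing]\label{thm:mixing}
For every $F\in L^2(\mu)$ we have $\Pt_tF\to\int F\,d\mu$ weakly in $L^2(\mu)$ as $t\to\infty$. In particular $\lambda\Pt_t(A)\to\mu(A)$ for every probability measure $\lambda\ll\mu$ and every Borel set $A\subset\X$.
\end{Thm}

Solutions of finite energy keep finite energy, whereas $H=\infty$ holds $\mu$-almost surely. For the linear equation their mean energy stays bounded, because every forced mode is also damped. The cubic term changes this.

\begin{Thm}[Unbounded growth of the energy]\label{thm:growth}
There is no invariant probability measure with $\int H\,d\nu<\infty$. For every initial datum in $H^1\times L^2$,
\[
\lim_{t\to\infty}\frac1t\int_0^tH(z(r))\,dr=\infty\qquad\text{almost surely.}
\]
\end{Thm}

For arbitrary data in $\X$ we obtain a conditional statement.

\begin{Cor}[Convergence of time averages]\label{cor:averages}
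Let $z(0)\in\X$ and $1/3<s'<s$. Almost surely, the measures $t_n^{-1}\int_0^{t_n}\delta_{z(r)}\,dr$ converge weakly to $\mu$ on $\X^{s'}$ along every sequence $t_n\to\infty$ for which $t_n^{-1}\int_0^{t_n}\|z(r)\|_\X^7\,dr$ is bounded.
\end{Cor}

\subsection{Framework, Proof Strategies, and Mathematical Challenges}

Our starting point is the device behind the Foias--Prodi estimate of Glatt-Holtz, Martinez and Richards \cite{GHMR21}, which they trace to Ghidaglia \cite{Ghi88}. One measures the difference of two solutions by the Hamiltonian expanded around one of them. The top order terms then cancel in the time derivative. In \cite{GHMR21} the remainder is absorbed by the damping and by a control on finitely many modes. We have no damping to absorb it, and so we ask how large it is. In Section~\ref{sec:ham} we show that it is of \emph{trace class}. The cancellation is essential: the linearized nonlinearity has singular values of order $1/n$, which are not summable.

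Section~\ref{sec:entropy} converts this into a statement about an arbitrary invariant measure $\nu$. We replace the entropy of $\nu$, which has no meaning, by the information that survives when the state is observed through a Gaussian noise of size $\eps$. A map that is an isometry up to a trace class error changes this quantity by an amount bounded uniformly in $\eps$. It follows that the mutual information $I(W;z(t))$ is finite in the stationary regime. Hypoellipticity then shows that $\nu$ spreads in every direction at small scales, and the bound improves to
\begin{equation}\label{eq:sharp:intro}
I(W;z(t))\le\gamma mt,\qquad m=\dim E_K .
\end{equation}
The right side is the rate of volume contraction multiplied by $t$. In finite dimensions, relations of this kind go back to Furstenberg; see Baxendale \cite{Bax89} and \cite{BBP22}.

In Section~\ref{sec:rigid} we show that \eqref{eq:sharp:intro} is an equality when the mean heat flux from the bath vanishes. The proof uses time reversal, as in \cite{LS99}. Equality forces every controlled flow to act on $\nu$ exactly as it acts on $\mu$. Fast controls in the style of \cite{AS05,GHM18} extend this to all translations by trigonometric polynomials, and that identifies $\nu$.

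It remains to see that no energy is exchanged with infinitely high frequencies. This is done in Section~\ref{sec:proofs} with the commutator estimate of Constantin, E and Titi \cite{CET94}, and it explains the Onsager exponent $1/3$ in our hypotheses.

\section{Mathematical Background and Notational Conventions}

Constants $C$ depend only on $s,K,\gamma,T$ unless we say otherwise. We write $\lb\cdot,\cdot\rb$ and $|\cdot|$ for the inner product and norm of $L^2(\T)$. The projection onto $E_n$ is $\Pi_n$, and it acts componentwise on pairs.

\subsection{The Functional Setting}

Fix an even $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For dyadic $N\geq1$ let $S_N$ be the Fourier multiplier with symbol $\chi(k/N)$, and set $\Delta_1=S_1$ and $\Delta_N=S_N-S_{N/2}$ for $N\ge2$. We use the norms
\[
\|z\|_\X=\sup_N\big(N^s\|\Delta_Nu\|_{L^\infty}+N^{s-1}\|\Delta_Np\|_{L^\infty}\big),\qquad
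\|z\|_a^2=\sum_NN^{2a-2}\big(|\Lambda\Delta_Nu|^2+|\Delta_Np|^2\big).
\]
The second defines $\Hs^a=H^a\times H^{a-1}$, on which the linear Klein--Gordon group $U(t)$ is unitary. We put $\Hs=\Hs^{1/4}$. Then $\Hs^1\subset\X\subset\Hs$, and the first embedding is compact. We will use the standard estimates
\begin{equation}\label{eq:LP}
\|u-S_Nu\|_{L^\infty}\le CN^{-s}\|z\|_\X,\qquad \|S_Np\|_{L^\infty}\le CN^{1-s}\|z\|_\X,
\end{equation}
\begin{equation}\label{eq:mult}
\|Vw\|_{H^a}\le C_a\|V\|_{C^s}\|w\|_{H^a}\quad(|a|<s),\qquad |[\Delta_N,V]w|\le CN^{-s}\|V\|_{C^s}|w| .
\end{equation}

Let $(e_k)$ be the orthonormal basis of $\Hs$ made of multiples of $(\phi,0)$ and $(0,\phi)$, where $\phi$ runs through $1,\cos nx,\sin nx$. It is orthogonal in every $\Hs^a$, and it identifies $\Hs$ with $\ell^2\subset\R^\N$. An element of frequency $n\ge1$ has $\|e_k\|_{-1/3}^2\le Cn^{-7/6}$, so that
\begin{equation}\label{eq:HS}
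\sum_k\|e_k\|_{-1/3}^2<\infty .
\end{equation}

\subsection{Well-Posedness and the Markovian Setting}

Let $\Omega=\{\omega\in C([0,1];E_K):\omega(0)=0\}$, with Wiener measure $\WW$. Since the noise is additive, \eqref{eq:main} makes sense with any $\omega\in\Omega$ in place of $W$. The following facts are proved in Appendix~\ref{sec:appendix}.

\begin{Prop}\label{prop:wp}
\begin{itemize}
\item[(i)] For $t_0\in[0,1]$, $z_0\in\X$ and $\omega\in\Omega$ there is a unique solution $z\in C([0,1];\X)$ with $z(t_0)=z_0$. It is a real analytic function of $(z_0,\omega)$, bounded on bounded sets, and
\begin{equation}\label{eq:sup}
\sup_{[0,1]}\|z\|_\X\le C\Big(\|z_0\|_\X+\|\omega\|_{L^\infty}+\int_0^1\|z\|_\X^3\,dr\Big).
\end{equation}
\item[(ii)] The Gibbs measure $\mu$ is invariant.
\item[(iii)] If $z(0)\in\Hs^1$, then $z$ remains in $\Hs^1$ and $dH=\sigma\lb\Pi p,dW\rb+\gamma(mT-|\Pi p|^2)\,dt$.
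\end{itemize}
\end{Prop}

We write $\Phi_{t,\omega}$ for the homeomorphism $z(0)\mapsto z(t)$ of $\X$. The \emph{size} of a solution is the pair $j=(j_1,j_2)\in\N^2$ given by
\begin{equation}\label{eq:size}
j_1=\Big\lceil1+\sup_{[0,1]}\|u\|_{L^\infty}\Big\rceil,\qquad j_2=\Big\lceil1+\sup_{[0,1]}\|z\|_\X\Big\rceil,\qquad\text{and we set } R=j_1j_2 .
\end{equation}
The \emph{heat} received from the bath is the continuous function
\begin{equation}\label{eq:heat}
Q_t(z(0),\omega)=\tfrac12|\Pi p(t)|^2-\tfrac12|\Pi p(0)|^2+\int_0^t\lb\Pi p,\Lambda^2u+u^3\rb\,dr .
\end{equation}
If $\omega\in C^1$, then $Q_t=\int_0^t\lb\Pi p,\sigma\dot\omega-\gamma\Pi p\rb\,dr$. If $\omega=W$ is independent of $z(0)$, It\^o's formula gives
\begin{equation}\label{eq:heat:ito}
Q_t=\sigma\int_0^t\lb\Pi p,dW\rb+\gamma\int_0^t(mT-|\Pi p|^2)\,dr .
\end{equation}

\subsection{Relative Entropy and Mutual Information}

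We write $\Ent(\cdot|\cdot)$ for relative entropy. The mutual information $I(\xi;\eta)$ is the relative entropy of the joint law with respect to the product of the marginals. We use its chain rule and its lower semicontinuity under convergence in law; see \cite{Gra11}. We also need the following result.

\begin{Thm}[\cite{GSV05,PP09}]\label{thm:immse}
Let $\xi$ be a bounded random vector in $\R^n$ and let $g$ be an independent standard Gaussian vector. For $a\in[0,\infty)^n$ put $y=(\sqrt{a_k}\,\xi_k+g_k)_k$ and $\Gamma=\mathrm{Cov}(\xi\,|\,y)$. Then $a\mapsto I(\xi;y)$ is concave, and its partial derivatives are $\frac12\E\,\Gamma_{kk}$.
\end{Thm}

Concavity holds because the Hessian is $(-\frac12\E\,\Gamma_{kl}^2)_{k,l}$, which is nonpositive by the Schur product theorem.

\section{The Modified Hamiltonian Functional}\label{sec:ham}

Let $z=(u,p)$ and $z'=(u',p')$ be two solutions driven by the same path $\omega$. Their difference is a solution $\bw=(w,\dot w)$ of
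\begin{equation}\label{eq:diff}
\ddot w+\Lambda^2w+Vw+\gamma\Pi\dot w=0,\qquad V=u^2+uu'+u'^2 .
\end{equation}
For $z=z'$ this is the linearized equation. By \eqref{eq:mult} the operator $B(t)\bw=(0,Vw+\gamma\Pi\dot w)$ is bounded on $\Hs^a$ for $|a|<s$, so \eqref{eq:diff} can be solved forward and backward in these spaces. Given $0\le t_0<t_1\le1$, define a quadratic form on $\Hs$ by
\[
\Qf_{z,z'}(\bw_1)=\|\bw(t_0)\|_\Hs^2-\|\bw(t_1)\|_\Hs^2,
\]
where $\bw$ solves \eqref{eq:diff} with $\bw(t_1)=\bw_1$. The result of this section bounds this form and its trace.

\begin{Thm}\label{thm:trace}
Suppose that $z$ and $z'$ have the same size $j$ and that $\tau=t_1-t_0\le1/R$. Then
\begin{equation}\label{eq:trace:class}
|\Qf_{z,z'}(\bw_1)|\le CR\tau^{5/6}\|\bw_1\|_{-1/3}^2\qquad\text{for all }\bw_1\in\Hs,
\end{equation}
\begin{equation}\label{eq:trace}
\sum_{e_k\in E_n\times E_n}\Qf_{z,z'}(e_k)\le2\gamma m\tau+CR^2\tau^2\qquad\text{for all }n\ge K.
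\end{equation}
\end{Thm}

\subsection{The Cancellation: Proof of \eqref{eq:trace:class}}

Normalize $\|\bw_1\|_{-1/3}=1$. We have $\|V\|_{C^s}\le CR$, so Gr\"onwall's inequality gives $\|\bw(t)\|_{-1/3}\le C$ on $[t_0,t_1]$. With $w_N=\Delta_Nw$ it follows that
\[
|w_N|\le CN^{1/3},\qquad|\dot w_N|\le CN^{4/3},\qquad|\Pi\dot w_N|\le C,\qquad|\Delta_N(Vw)|\le CRN^{1/3}.
\]
Put $\En_N=|\dot w_N|^2+|\Lambda w_N|^2$, so that $\|\bw\|_\Hs^2=\sum_NN^{-3/2}\En_N$. Then
\begin{equation}\label{eq:crude}
\Big|\frac{d}{dt}\En_N\Big|=2\big|\lb\dot w_N,\Delta_N(Vw)\rb+\gamma|\Pi\dot w_N|^2\big|\le CRN^{5/3}.
\end{equation}
This is not summable against $N^{-3/2}$, and we use it only for $N\le1/\tau$.

For larger $N$, let $V_N$ be defined like $V$ with $S_Nu$ and $S_Nu'$ in place of $u$ and $u'$. We introduce the modified Hamiltonian
\[
\tilde\En_N=\En_N+\int_\T V_Nw_N^2\,dx .
\]
The term $\lb\dot w_N,V_Nw_N\rb$ cancels in its derivative, which leaves
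\begin{equation}\label{eq:cancel}
\frac{d}{dt}\tilde\En_N=\int_\T\dot V_Nw_N^2\,dx-2\lb\dot w_N,[\Delta_N,V]w+(V-V_N)w_N\rb-2\gamma|\Pi\dot w_N|^2 .
\end{equation}
By \eqref{eq:LP} we have $\|\dot V_N\|_{L^\infty}\le CRN^{1-s}$ and $\|V-V_N\|_{L^\infty}\le CRN^{-s}$. To treat the commutator, note that $[\Delta_N,V]\Delta_M=\Delta_N[V,\Delta_M]$ for $M\ge8N$. Hence \eqref{eq:mult} shows that $[\Delta_N,V]\Delta_M$ has norm at most $CR\max(M,N)^{-s}$ on $L^2$, for all $M$. Since $s>1/3$,
\[
|[\Delta_N,V]w|\le CR\sum_M\max(M,N)^{-s}M^{1/3}\le CRN^{1/3-s}.
\]
The right side of \eqref{eq:cancel} is therefore at most $CRN^{5/3-s}$ in absolute value. Also $|\tilde\En_N-\En_N|\le CRN^{2/3}$. Together with \eqref{eq:crude} this gives
\[
|\Qf_{z,z'}(\bw_1)|\le CR\sum_{N\le1/\tau}\tau N^{1/6}+CR\sum_{N>1/\tau}\big(N^{-5/6}+\tau N^{1/6-s}\big)\le CR\tau^{5/6}.\tag*{\qed}
\]

\subsection{The Trace: Proof of \eqref{eq:trace}}

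The embedding $H^{1/4}\subset H^{-3/4}$ is Hilbert--Schmidt. So $B(t)$ is Hilbert--Schmidt on $\Hs$, with norm at most $CR$, and the same holds for $\tilde B(t)=U(t_1-t)B(t)U(t-t_1)$. Write $U(t_1-t)\bw(t)=M(t)\bw_1$. Then $M(t)=\mathrm{Id}+\int_t^{t_1}\tilde BM\,dr$ and $\|M(t)\|\le C$. Iterating once,
\[
M(t_0)=\mathrm{Id}+K_1+K_2,\qquad K_1=\int_{t_0}^{t_1}\tilde B\,dt,\qquad K_2=\int_{t_0}^{t_1}\tilde B(t)\int_t^{t_1}\tilde B(r)M(r)\,dr\,dt .
\]
The Hilbert--Schmidt norm of $K_1$ is at most $CR\tau$, and the trace norm of $K_2$ is at most $CR^2\tau^2$. As $U$ is unitary, the sum in \eqref{eq:trace} equals
\[
2\tr(\Pi_nK_1\Pi_n)+2\tr(\Pi_nK_2\Pi_n)+\|(K_1+K_2)\Pi_n\|_{HS}^2 .
\]
Finally $\Pi_n$ commutes with $U$, and the operator $\bw\mapsto(0,Vw)$ has zero diagonal. Hence $\tr(\Pi_n\tilde B\Pi_n)=\tr(\Pi_nB\Pi_n)=\gamma m$, and \eqref{eq:trace} follows.\qed

\section{Entropy Estimates for Stationary Solutions}\label{sec:entropy}

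In this section $\nu$ is an invariant probability measure on $\X$. The initial datum $z(0)$ has law $\nu$ and is independent of $W$, which we regard as a random element of $\Omega$. The size $j$ and the number $R$ in \eqref{eq:size} are now random.

\begin{Thm}\label{thm:entropy}
Assume that
\begin{equation}\label{eq:moments}
\int\|z\|_\Hs^2\,\nu(dz)<\infty,\qquad\E R^{7/6}<\infty .
\end{equation}
Then $I(W;z(t))\le\gamma mt$ for all $t\in(0,1]$.
\end{Thm}

Let $g=(g_k)$ be a sequence of independent standard Gaussians, independent of everything else. If $\xi$ has law $\lambda$ on $\Hs$, we define
\[
\Sn_\eps(\lambda)=I(\xi;\xi+\eps g),
\]
where $\xi+\eps g$ takes values in $\R^\N$. Comparison with the law of $\eps g$ shows that $\Sn_\eps(\lambda)\le\E\|\xi\|_\Hs^2/(2\eps^2)$.

The sharp constant in Theorem~\ref{thm:entropy} depends on the following property. It is a form of closability of the gradient, and says that the tangent space of the measure in the sense of \cite{BBS97} is everything.

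\begin{Def}
A probability measure $\lambda$ on $\Hs$ is \emph{flat} if $\nabla f_n\to0$ weakly in $L^2(\lambda;\Hs)$ whenever $f_n\in C^1(\Hs)$, $\|\nabla f_n\|_\Hs\le1$ and $\sup|f_n|\to0$.
\end{Def}

Since the gradients are uniformly bounded, flatness passes from $\lambda$ to every probability measure $\lambda'\ll\lambda$.

We first estimate the change of $\Sn_\eps$ over a short time. We then prove in turn that $I(W;z(t))$ is finite, that $\nu$ is flat, and that the sharp bound holds.

\subsection{The Loss of Entropy in One Step}

Let $(\xi_0,\xi_1)$ be a bounded random variable in $\Hs\times\Hs$ with marginals $\lambda_0,\lambda_1$. Put $y=\xi_1+\eps g$. Let $(\xi_0',\xi_1')$ be a conditionally independent copy of $(\xi_0,\xi_1)$ given $y$, and let $w_k$ be the coordinates of $(\xi_1-\xi_1')/\eps$.

\begin{Lem}\label{lem:channel}
\begin{itemize}
\item[(i)] $\Sn_\eps(\lambda_0)-\Sn_\eps(\lambda_1)\le\frac1{4\eps^2}\E\big(\|\xi_0-\xi_0'\|_\Hs^2-\|\xi_1-\xi_1'\|_\Hs^2\big)$.
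\item[(ii)] $\E w_k^4\le48$. If $\phi$ is a Borel map from $\Hs$ to a separable Banach space, then $\phi(\xi_1)-\phi(\xi_1')\to0$ in probability as $\eps\to0$.
\item[(iii)] If $\lambda_1$ is flat and $a$ is a bounded Borel function, then $\E[a(\xi_1)w_kw_l]\to2\delta_{kl}\E a(\xi_1)$ as $\eps\to0$.
\end{itemize}
\end{Lem}

\begin{proof}
(i) Apply Theorem~\ref{thm:immse} to $(\Pi_n\xi_0,\Pi_n\xi_1)$, with one parameter for each of the two blocks. By concavity, the value at $(\eps^{-2},0)$ lies below the tangent plane at $(0,\eps^{-2})$. Thus
\[
I(\xi_0;\Pi_n(\xi_0+\eps g))-I(\xi_1;\Pi_ny)\le\frac{v_0^n-v_1^n}{2\eps^2},\qquad v_i^n=\E\big\|\Pi_n\xi_i-\E[\Pi_n\xi_i\,|\,\Pi_ny]\big\|_\Hs^2 .
\]
As $n\to\infty$ the two informations increase to $\Sn_\eps(\lambda_0)$ and $\Sn_\eps(\lambda_1)$. By martingale convergence, $v_i^n\to\frac12\E\|\xi_i-\xi_i'\|_\Hs^2$.

(ii) Put $g'=(y-\xi_1')/\eps$. Then $(\xi_1',g')$ has the same law as $(\xi_1,g)$, and $w_k=g_k'-g_k$. This gives the moment bound. It also gives $\E\|\xi_1-\xi_1'\|_\Hs^2\le C_n\eps^2+4\E\|\xi_1-\Pi_n\xi_1\|_\Hs^2$ for every $n$, so that $\xi_1-\xi_1'\to0$ in probability. Both variables have the fixed law $\lambda_1$, and the claim about $\phi$ follows from Lusin's theorem.

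(iii) Let $\hat g_l(y)=\E[g_l\,|\,y]$, let $\psi=\operatorname{sign}\hat g_l$, and put $f_\eps(z)=\eps\,\E\psi(z+\eps g)$. By the Cameron--Martin formula, $f_\eps\in C^1(\Hs)$ and $\partial_kf_\eps(z)=\E[g_k\psi(z+\eps g)]$. Thus $|f_\eps|\le\eps$, and $\|\nabla f_\eps\|_\Hs\le1$ by Bessel's inequality. Flatness gives
\[
\E|\hat g_l|=\int\partial_lf_\eps\,d\lambda_1\to0 .
\]
Since $\E\hat g_l^4\le3$, we have $\hat g_l\to0$ in $L^2$. Now expand $w_kw_l=(g_k'-g_k)(g_l'-g_l)$. We have $\E[a(\xi_1)g_kg_l]=\delta_{kl}\E a(\xi_1)$. The term with $g_k'g_l'$ has the same limit, because (ii) allows us to replace $a(\xi_1)$ by $a(\xi_1')$. The cross terms vanish in the limit, since $\E[a(\xi_1)g_kg_l']=\E[a(\xi_1)g_k\hat g_l]$.
\end{proof}

\begin{Lem}\label{lem:step}
Fix $\omega\in\Omega$ and $j\in\N^2$. Let $\lambda$ be a probability measure carried by initial data whose solutions have size $j$, and put $\lambda_t=(\Phi_{t,\omega})_*\lambda$. If $\tau=t_1-t_0\le1/R$, then
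\begin{equation}\label{eq:step}
\Sn_\eps(\lambda_{t_0})-\Sn_\eps(\lambda_{t_1})\le CR\tau^{5/6}\qquad\text{for all }\eps>0 .
\end{equation}
If $\lambda_{t_1}$ is flat, the upper limit of the left side as $\eps\to0$ is at most $\gamma m\tau+CR^2\tau^2$.
\end{Lem}

\begin{proof}
Take $\xi_i=z(t_i)$ in Lemma~\ref{lem:channel}, where $z(0)$ has law $\lambda$. The copy is of the form $\xi_i'=z'(t_i)$ for another solution $z'$ of size $j$. The difference $z-z'$ solves \eqref{eq:diff}, and so
\[
\Sn_\eps(\lambda_{t_0})-\Sn_\eps(\lambda_{t_1})\le\tfrac14\E\,\Qf_{z,z'}(\bw_1),\qquad\bw_1=\sum_kw_ke_k .
\]
Now \eqref{eq:step} follows from \eqref{eq:trace:class}, \eqref{eq:HS} and Lemma~\ref{lem:channel}(ii).

By polarization, the same three facts show that replacing $\bw_1$ by $\Pi_n\bw_1$ produces an error that tends to zero as $n\to\infty$, uniformly in $\eps$. Fix $n$. The matrix entries of $\Qf_{z,z'}$ are bounded, and they are continuous functions of $(\xi_1,\xi_1')\in\X^2$. Lemma~\ref{lem:channel}(ii), with $\phi$ equal to the identity on $\X$ and zero elsewhere, shows that $\xi_1-\xi_1'\to0$ in probability in $\X$. We may therefore replace $\Qf_{z,z'}$ by $\Qf_{z,z}$. If $\lambda_{t_1}$ is flat, Lemma~\ref{lem:channel}(iii) gives
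\[
\tfrac14\E\,\Qf_{z,z}(\Pi_n\bw_1)\to\tfrac12\E\sum_{e_k\in E_n\times E_n}\Qf_{z,z}(e_k),
\]
and we conclude by \eqref{eq:trace}.
\end{proof}

\subsection{Finiteness of the Mutual Information}

Let $\lambda^{W,j}$ be the conditional law of $z(0)$ given $(W,j)$, and put
\[
D_\eps=\Sn_\eps(\lambda^{W,j})-\Sn_\eps\big((\Phi_{t,W})_*\lambda^{W,j}\big).
\]
Dividing $[0,t]$ into $R$ equal steps and using \eqref{eq:step}, we find
\begin{equation}\label{eq:dominate}
D_\eps\le CR^{7/6}.
\end{equation}

\begin{Lem}\label{lem:finite}
Under \eqref{eq:moments} we have $I(W;z(t))\le\limsup_{\eps\to0}\E D_\eps<\infty$ for $t\in(0,1]$.
\end{Lem}

\begin{proof}
Put $y_r=z(r)+\eps g$. Let $h$ be the conditional Shannon entropy of $j$ given $W$, which is finite because $\E R<\infty$. We compute the finite number $\Sn_\eps(\nu)$ at times $0$ and $t$ with the chain rule:
\begin{align*}
\Sn_\eps(\nu)&=I(z(0);y_0\,|\,W)\le h+\E\,\Sn_\eps(\lambda^{W,j}),\\
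\Sn_\eps(\nu)&=I(z(0),W;y_t)=I(W;y_t)+I(j;y_t\,|\,W)+\E\,\Sn_\eps\big((\Phi_{t,W})_*\lambda^{W,j}\big).
\end{align*}
Hence $I(W;y_t)+I(j;y_t\,|\,W)\le h+\E D_\eps$. As $\eps\to0$ we have $y_t\to z(t)$ in $\R^\N$. By lower semicontinuity and Fatou's lemma, the lower limit of the left side is at least $I(W;z(t))+I(j;z(t)\,|\,W)$. The flow is invertible, so $j$ is a function of $(z(t),W)$, and $I(j;z(t)\,|\,W)=h$. This proves the first inequality. The second follows from \eqref{eq:dominate}.
\end{proof}

In particular, for each $t\in(0,1]$,
\begin{equation}\label{eq:ac}
\mathrm{Law}(z(t),W)\ll\nu\otimes\WW,\qquad\text{that is,}\qquad(\Phi_{t,\omega})_*\nu\ll\nu\ \text{ for $\WW$-a.e. }\omega .
\end{equation}

\subsection{Flatness of the Invariant Measure}

\begin{Lem}\label{lem:flat}
Under \eqref{eq:moments}, the measure $\nu$ is flat.
\end{Lem}

\begin{proof}
Let $f_n$ be as in the definition, and let $Z$ be a weak limit point of $\nabla f_n$ in $L^2(\nu;\Hs)$. We must show that $Z=0$. Denote by $J_{r}$ the propagator of the linearized equation from time $r$ to time $1$.

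\emph{Step 1: $Z$ is orthogonal to the directions generated by the noise.} Let $k\in\Omega$ be smooth. The derivative of $z(1)$ with respect to the path in the direction $k$ is
\[
\partial_kz(1)=\sigma\int_0^1J_r(0,\dot k(r))\,dr,
\]
and it is bounded on bounded sets. Let $\rho(z(0),W)$ be a Lipschitz function with bounded support. Gaussian integration by parts gives
\[
\E\big[\rho\,\lb\nabla f_n(z(1)),\partial_kz(1)\rb_\Hs\big]=\E\Big[f_n(z(1))\Big(\rho\int_0^1\lb\dot k,dW\rb-\partial_k\rho\Big)\Big]\to0 .
\]
Since $z(1)$ has law $\nu$, the left side converges along a subsequence to $\E[\rho\,\lb Z(z(1)),\partial_kz(1)\rb_\Hs]$. We vary $\rho$, and then let $k$ run through a countable dense set. It follows that, almost surely,
\begin{equation}\label{eq:orth}
\lb Z(z(1)),J_r(0,\phi)\rb_\Hs=0\qquad\text{for all }r\in[0,1],\ \phi\in E_K .
\end{equation}

\emph{Step 2: the relation holds for every path.} We now parametrize solutions by $(z(1),\omega)$. By \eqref{eq:ac}, for $\nu$-almost every value of $z(1)$, the relation \eqref{eq:orth} holds on a set of paths of positive Wiener measure. Fix such a value and put $\zeta=Z(z(1))$. For fixed $r$ and $\phi$, the left side of \eqref{eq:orth} is a real analytic function $a$ on $\Omega$.

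Suppose that $a\not\equiv0$. Then at each point some iterated derivative of $a$, along directions from a fixed countable dense set of smooth paths, is nonzero. So $\{a=0\}$ is covered by countably many sets of the form $\{b=0,\ \partial_kb\ne0\}$. Such a set meets each line of direction $k$ in a discrete set, and hence it is $\WW$-null. This is a contradiction. Therefore \eqref{eq:orth} holds for all $\omega\in\Omega$.

\emph{Step 3: induction on the frequency.} Put
\[
a(r,\phi)=\lb\zeta,J_r(0,\phi)\rb_\Hs,\qquad b(r,\phi)=\lb\zeta,J_r(\phi,0)\rb_\Hs .
\]
For a trigonometric polynomial $\phi$, the linearized equation gives
\[
\partial_ra(r,\phi)=-b(r,\phi)+\gamma a(r,\Pi\phi),\qquad\partial_rb(r,\phi)=a\big(r,\Lambda^2\phi+3u(r)^2\phi\big).
\]
Suppose that, for some $n\ge K$, we have $a(r,\phi)=0$ for all $\phi\in E_n$, all $r$ and all $\omega$. Then for the same $\phi$, $r$ and $\omega$,
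\begin{equation}\label{eq:bracket}
b(r,\phi)=0,\qquad a(r,u(r)^2\phi)=0 .
\end{equation}

Fix $\omega$, $r<1$, $h\in E_K$ and a small $\delta>0$. Choose a smooth $\theta:[0,1]\to[0,1]$ that equals $1$ on $[0,r]$ and $0$ on $[r+\delta,1]$. Replace $\omega$ by $\omega+k$, where
\[
\sigma\dot k=(\ddot\theta+\gamma\dot\theta)h+\theta\Lambda^2h\in E_K .
\]
The new solution with the same value at time $1$ is $v+\theta h$, where $v$ solves the equation with path $\omega$ and nonlinearity $(v+\theta h)^3$. Thus $v=u$ on $[r+\delta,1]$. On $[r,r+\delta]$, the function $v$ is bounded in $C^s$ uniformly in $\delta$, and $v(r)\to u(r)$ in $C^s$ as $\delta\to0$. The new propagator therefore converges to $J_r$ in operator norm.

Applying \eqref{eq:bracket} to the new path and letting $\delta\to0$, we obtain $a(r,(u(r)+h)^2\phi)=0$. This holds for all $h\in E_K$, so $a(r,h^2\phi)=0$. The functions $h^2\phi$ span $E_{n+2K}$, and the case $r=1$ follows by continuity. By induction, $a$ and $b$ vanish on all trigonometric polynomials. Taking $r=1$ gives $\zeta=0$.
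\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}

By \eqref{eq:ac} and Lemma~\ref{lem:flat}, almost surely the measures $(\Phi_{r,W})_*\lambda^{W,j}$ are flat for all rational multiples $r\in(0,t]$ of $t$. Divide $[0,t]$ into $n\ge R$ equal steps. Lemma~\ref{lem:step} gives
\[
\limsup_{\eps\to0}D_\eps\le\gamma mt+CR^2/n .
\]
Letting $n\to\infty$, we get $\limsup_{\eps\to0}D_\eps\le\gamma mt$ almost surely. By \eqref{eq:dominate} and Fatou's lemma, $\limsup_{\eps\to0}\E D_\eps\le\gamma mt$. Lemma~\ref{lem:finite} completes the proof.\qed

\section{Rigidity in the Absence of Heat Flux}\label{sec:rigid}

Put $c_{t,\omega}(z)=\beta Q_t(z,\omega)+\gamma mt$. In a finite dimensional model, $Q_t$ is the change in energy and $e^{-\gamma mt}$ is the Jacobian of the flow. So $\Phi_{t,\omega}$ would map $e^{-c_{t,\omega}}\mu$ to $\mu$. We show that $\nu$ obeys the same rule, and that this rule characterizes $\mu$.

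\begin{Prop}\label{prop:density}
Let $\nu$ be an invariant probability measure that satisfies \eqref{eq:moments} and
\begin{equation}\label{eq:balance}
\int|\Pi p|^2\,d\nu=mT .
\end{equation}
Then for each $t\in(0,1]$ we have $(\Phi_{t,\omega})_*(e^{-c_{t,\omega}}\nu)=\nu$ for $\WW$-almost every $\omega$.
\end{Prop}

We state the characterization for a family of measures, as is needed for mixing.

\begin{Prop}\label{prop:rigid}
Let $(\nu_r)_{r\ge0}$ be a weakly continuous family of probability measures on $\X$. Suppose that for all $r\ge0$ and $t\in(0,1]$ we have $(\Phi_{t,\omega})_*(e^{-c_{t,\omega}}\nu_r)=\nu_{r+t}$ for $\WW$-almost every $\omega$. Then $\nu_r=\mu$ for all $r$.
\end{Prop}

\subsection{Time Reversal: Proof of Proposition~\ref{prop:density}}

Let $\QQ$ be the law of $(z(t),W)$, and put $F(z,\omega)=c_{t,\omega}(\Phi_{t,\omega}^{-1}z)$. By \eqref{eq:heat:ito} and \eqref{eq:balance} we have $\E Q_t=0$. Hence $\int F\,d\QQ=\gamma mt$.

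Next fix $z$ and let $\omega$ have law $\WW$. Consider the solution that equals $z$ at time $t$. Its reversed momentum $\check p(r)=p(t-r)$ is adapted to the Brownian motion $\check W(r)=\omega(t)-\omega(t-r)$, and
\[
d\,\Pi\check p=\big(\Pi(\Lambda^2u+u^3)(t-r)+\gamma\Pi\check p\big)\,dr-\sigma\,d\check W .
\]
It\^o's formula for $\frac12|\Pi\check p|^2$ and \eqref{eq:heat} give
\[
F=\beta\sigma\int_0^t\lb\Pi\check p,d\check W\rb-\frac{(\beta\sigma)^2}{2}\int_0^t|\Pi\check p|^2\,dr .
\]
So $e^F$ is a stochastic exponential, and $\kappa=\int e^F\,d(\nu\otimes\WW)\le1$. By Theorem~\ref{thm:entropy},
\[
0\le\Ent\big(\QQ\,\big|\,\kappa^{-1}e^F\,\nu\otimes\WW\big)=I(W;z(t))-\int F\,d\QQ+\log\kappa\le0 .
\]
Therefore $\kappa=1$ and $e^{-F}\QQ=\nu\otimes\WW$. Disintegrating with respect to $\omega$ gives the claim.\qed

\subsection{Fast Controls: Proof of Proposition~\ref{prop:rigid}}

Let $\Psi:\X\to\X$ and $c:\X\to\R$ be Borel, and let $t\ge0$. Call the triple $(\Psi,c,t)$ \emph{admissible} if
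\[
\int\varphi(\Psi z)\,e^{-c(z)}\,\nu_r(dz)\le\int\varphi\,d\nu_{r+t}
\]
for all $r\ge0$ and all bounded continuous $\varphi\ge0$. The inequality then holds for all Borel $\varphi\ge0$. Admissible triples can be composed, with weight $c_1+c_2\circ\Psi_1$ and duration $t_1+t_2$. By Fatou's lemma and weak continuity, pointwise limits of admissible triples are admissible. A set of full Wiener measure is dense, so $(\Phi_{t,\omega},c_{t,\omega},t)$ is admissible for \emph{every} $\omega\in\Omega$.

For a pair $e$ of trigonometric polynomials, let $\tau_e$ be the translation by $e$. Let $H_e(z)$ be the continuous polynomial on $\X$ obtained by expanding $H(z+e)-H(z)$. Call $e$ \emph{good} if $(\tau_e,\beta H_e,0)$ is admissible. Sums of good pairs are good. In the first three steps, $z=(u_0,p_0)$ is fixed, constants may depend on $z$ and $h$, and $\delta\to0$.

\emph{Step 1: $(0,h)$ is good for $h\in E_K$.} Take $t=\delta$ and $\sigma\omega(r)=rh/\delta$. Then $\Phi_{\delta,\omega}z\to z+(0,h)$, and $Q_\delta\to H_{(0,h)}(z)$ by \eqref{eq:heat}.

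\emph{Step 2: if $\{0\}\times E_n$ is good, then so is $E_n\times\{0\}$.} Let $h\in E_n$ and consider
\[
\Psi_\delta=\tau_{(0,-h/\delta)}\circ\Phi_{\delta,\omega}\circ\tau_{(0,h/\delta)},\qquad\sigma\dot\omega=\gamma\Pi h/\delta .
\]
Write the solution on $[0,\delta]$ as $(u,p)=(v+rh/\delta,\;q+h/\delta)$. Then $(v,q)$ starts from $z$ and solves
\[
\dot v=q,\qquad\dot q=-\Lambda^2(v+rh/\delta)-(v+rh/\delta)^3-\gamma\Pi q .
\]
Since $r/\delta\le1$, we have $(v,q)\to z$ in $\X$ uniformly on $[0,\delta]$. Thus $\Psi_\delta z\to z+(h,0)$.

The two translations contribute $\beta\delta^{-1}\lb q(0)-q(\delta),h\rb$ to the weight, and the heat is $Q_\delta=-\gamma\int_0^\delta\lb\Pi q+\Pi h/\delta,\Pi q\rb\,dr$. Using the equation for $q$, we see that the terms $\gamma\delta^{-1}\lb\Pi q,h\rb$ cancel. The total weight is
\[
\frac\beta\delta\int_0^\delta\lb\Lambda^2u+u^3,h\rb\,dr+O(\delta)\ \longrightarrow\ \beta\int_0^1\lb\Lambda^2(u_0+\theta h)+(u_0+\theta h)^3,h\rb\,d\theta=\beta H_{(h,0)}(z).
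\]

\emph{Step 3: if $E_n\times\{0\}$ is good, then so is $\{0\}\times E_{3n}$.} Let $h\in E_n$ and consider
\[
\Psi_\delta=\tau_{(-h/\delta,0)}\circ\Phi_{\delta^3,0}\circ\tau_{(h/\delta,0)} .
\]
Write the solution on $[0,\delta^3]$ as $(v+h/\delta,q)$. Then
\[
\dot v=q,\qquad \dot q=-\Lambda^2v-\gamma\Pi q-\delta^{-1}\Lambda^2h-(v+h/\delta)^3 .
\]
The last two terms equal $-\delta^{-3}h^3+O(\delta^{-2})$ as long as $v$ is bounded. By Duhamel's formula and a continuity argument,
\begin{equation}\label{eq:fast}
(v,q)(r)=z-r\delta^{-3}(0,h^3)+o(1)\qquad\text{in }\X,\text{ uniformly on }[0,\delta^3].
\end{equation}
In particular $\Psi_\delta z\to z-(0,h^3)$, and the flow contributes $O(\delta^3)$ to the weight. With $v_1=v(\delta^3)$, the translations contribute $\beta$ times
\begin{equation}\label{eq:weight}
\delta^{-1}\big(\lb\Lambda^2h,u_0-v_1\rb+\lb h,u_0^3-v_1^3\rb\big)+\tfrac32\delta^{-2}\lb h^2,u_0^2-v_1^2\rb+\delta^{-3}\lb h^3,u_0-v_1\rb .
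\end{equation}

Choose a dyadic $N$ comparable to $\delta^{-3}$. From $\dot v=q$ and \eqref{eq:LP},
\[
\|v_1-u_0\|_{L^\infty}\le C(\delta^3N^{1-s}+N^{-s})\le C\delta^{3s}.
\]
So the first term of \eqref{eq:weight} is $O(\delta^{3s-1})$. For the second, write $v_1^2-u_0^2=(v_1-u_0)^2+2u_0(v_1-u_0)$ and put $\phi=h^2u_0\in C^s$. Summing over dyadic blocks gives $|\lb S_N\phi,q\rb|\le CN^{1-2s}$, because $s<1/2$. Hence
\[
|\lb\phi,v_1-u_0\rb|\le C\delta^3N^{1-2s}+C\|\phi-S_N\phi\|_{L^\infty}\|v_1-u_0\|_{L^\infty}\le C\delta^{6s},
\]
and the second term is $O(\delta^{6s-2})$. Both tend to zero since $s>1/3$. By \eqref{eq:fast}, the third term is
\[
-\delta^{-3}\int_0^{\delta^3}\lb h^3,q\rb\,dr\ \longrightarrow\ -\lb h^3,p_0\rb+\tfrac12|h^3|^2=H_{(0,-h^3)}(z).
\]
Thus $(0,-h^3)$ is good for every $h\in E_n$. By polarization, every element of $E_{3n}$ is a finite sum of such cubes.

\emph{Step 4: identification of the measure.} Since $K\ge1$, all pairs $e$ of trigonometric polynomials are good. The operations $\lambda\mapsto(\tau_{\pm e})_*(e^{-\beta H_{\pm e}}\lambda)$ preserve order and are inverse to each other. Neither increases $\nu_r$, so both fix it.

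Write $z=a+z^\perp$ with $a=\Pi_nz$. We have shown that the $\sigma$-finite measure $e^{\beta H_a(z^\perp)}\nu_r$ is invariant under translations by $E_n\times E_n$. It is therefore the product of Lebesgue measure in $a$ and a measure in $z^\perp$. So the conditional law of $a$ given $z^\perp$ has density proportional to $e^{-\beta H_a(z^\perp)}$. If $\varphi$ is a bounded function of finitely many modes and $n$ is large, this means that
\[
\int\varphi\,d\nu_r=\int\frac{\int\varphi(\tilde z)\,e^{-\beta G(\Pi_n\tilde u+u-\Pi_nu)}\,\mu_0(d\tilde z)}{\int e^{-\beta G(\Pi_n\tilde u+u-\Pi_nu)}\,\mu_0(d\tilde z)}\,\nu_r(dz).
\]
As $n\to\infty$ we have $\Pi_n\tilde u+u-\Pi_nu\to\tilde u$ in $H^{1/4}\subset L^4$. By bounded convergence, the right side tends to $\int\varphi\,d\mu$.\qed

\section{Uniqueness, Mixing and Growth of the Energy}\label{sec:proofs}

Propositions~\ref{prop:density} and \ref{prop:rigid} show that an invariant measure satisfying \eqref{eq:moments} and \eqref{eq:balance} equals $\mu$. We now deduce the main results.

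\subsection{The Energy Balance: Proof of Theorem~\ref{thm:unique}}

We have $R^{7/6}\le C(1+\sup_{[0,1]}\|z\|_\X)^{7/3}$. By \eqref{eq:sup}, Jensen's inequality and stationarity, the seventh moment of $\nu$ gives \eqref{eq:moments}.

For $N\ge K$, It\^o's formula and \eqref{eq:heat:ito} give
\[
H(S_Nz(1))-H(S_Nz(0))=Q_1+\int_0^1\lb S_Np,(S_Nu)^3-S_N(u^3)\rb\,dr .
\]
Following \cite{CET94}, expand $u(x-x')^3$ around $S_Nu(x)$ and integrate in $x'$ against the kernel of $S_N$. The linear term vanishes, and $|u(x-x')-S_Nu(x)|\le C(|x'|^s+N^{-s})\|z\|_\X$. Hence
\[
\|(S_Nu)^3-S_N(u^3)\|_{L^\infty}\le CN^{-2s}\|z\|_\X^3 .
\]
Taking expectations and using \eqref{eq:LP}, we get $|\E Q_1|\le CN^{1-3s}\int\|z\|_\X^4\,d\nu$. This tends to zero as $N\to\infty$, which proves \eqref{eq:balance}.\qed

\subsection{Proof of Theorem~\ref{thm:mixing}}

We use a standard argument for Hilbert space contractions \cite{Fog63}. It suffices to treat a bounded $F\ge0$ with $\int F\,d\mu=1$. Suppose that $t_n\to\infty$ and $\Pt_{t_n}F\to F_0$ weakly in $L^2(\mu)$. We must show that $F_0=1$.

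Let $z$ be the stationary solution with law $\mu$. The function $t\mapsto\|\Pt_tF\|_{L^2(\mu)}$ is nonincreasing. So for each $r\geq0$,
\[
\E\big|\Pt_{t_n-r}F(z(r))-\Pt_{t_n}F(z(0))\big|^2=\|\Pt_{t_n-r}F\|_{L^2(\mu)}^2-\|\Pt_{t_n}F\|_{L^2(\mu)}^2\to0 .
\]
The square integrable functions of $z(r)$ form a weakly closed subspace. Hence there is a probability density $F_r$ with $F_r(z(r))=F_0(z(0))$ almost surely.

The measures $\nu_r=F_r\mu=(F_0\mu)\Pt_r$ are weakly continuous in $r$. Moreover, $F_{r+t}\circ\Phi_{t,\omega}=F_r$ holds $\mu\otimes\WW$-almost everywhere. Proposition~\ref{prop:density} applies to $\mu$, and together with this identity it gives $(\Phi_{t,\omega})_*(e^{-c_{t,\omega}}\nu_r)=\nu_{r+t}$ for almost every $\omega$. By Proposition~\ref{prop:rigid}, $F_0=1$. The last assertion of the theorem follows by taking $F=\mathbf 1_A$, since $0\le\Pt_t\mathbf 1_A\le1$.\qed

\subsection{Proofs of Theorem~\ref{thm:growth} and Corollary~\ref{cor:averages}}

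Regard $H$ as a lower semicontinuous function on $\X$, equal to $+\infty$ outside $\Hs^1$. Suppose that $\nu$ is invariant and $\int H\,d\nu<\infty$. Proposition~\ref{prop:wp}(iii) gives \eqref{eq:balance}. With the Burkholder--Davis--Gundy inequality it also gives $\E\sup_{[0,1]}H<\infty$. Next,
\[
\|z\|_\X\le CH^{1/2},\qquad\|u\|_{L^\infty}\le C\|u\|_{L^4}^{2/3}\|u\|_{H^1}^{1/3}\le CH^{1/3}.
\]
Thus $R^{7/6}\le C(1+\sup_{[0,1]}H)^{35/36}$, and \eqref{eq:moments} holds. It follows that $\nu=\mu$. This is impossible, because white noise does not belong to $L^2$.

Now consider any solution. For $\varphi$ bounded and continuous and $t>0$, the variables
\[
\int_n^{n+1}\big(\varphi(z(r+t))-\Pt_t\varphi(z(r))\big)\,dr,\qquad n\in\N,
\]
are bounded, and two of them are orthogonal when their indices differ by more than $t+1$. Their averages therefore tend to zero almost surely. We apply this to a countable determining family of $\varphi$ and to rational $t$, and we use the Feller property. It follows that, almost surely, every weak limit point of the measures $t^{-1}\int_0^t\delta_{z(r)}\,dr$ as $t\to\infty$ is invariant.

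If the time averages of $H$ were bounded along a sequence $t_n\to\infty$, these measures would be tight in $\X$ along that sequence. A limit point would be invariant and have finite mean energy, which we have excluded. This proves Theorem~\ref{thm:growth}.

For Corollary~\ref{cor:averages}, we argue in the same way in $\X^{s'}$, into which $\X$ embeds compactly. Every limit point is invariant and has a finite seventh moment, so it equals $\mu$ by Theorem~\ref{thm:unique}.\qed

\subsection{Remarks on the Hypotheses}

\begin{Rmk}
Theorems~\ref{thm:unique} and \ref{thm:growth} fail for $K=0$. In that case the spatially constant states are invariant, and they carry an invariant measure of finite mean energy. They also fail for the linear equation, in which the modes $|k|>K$ decouple from the bath.
\end{Rmk}

\begin{Rmk}
Several questions remain open. We obtain no rate in Theorems~\ref{thm:mixing} and \ref{thm:growth}. We do not exclude invariant measures with heavy tails. We also do not know whether the bound assumed in Corollary~\ref{cor:averages} holds for every initial datum. Finally, for baths at different temperatures the entropy production need not vanish, and Section~\ref{sec:rigid} does not apply.
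\end{Rmk}

\appendix
\section{Well-Posedness and Invariance of the Gibbs Measure}\label{sec:appendix}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
(i) By d'Alembert's formula, the free wave group is strongly continuous on $\X$. The mass and friction terms are bounded perturbations of it. The stochastic convolution is defined for every $\omega\in\Omega$ by an integration by parts, and $z\mapsto(0,u^3)$ is a continuous cubic map of $\X$. Picard iteration thus gives local solutions in both time directions, and Duhamel's formula gives \eqref{eq:sup}.

Write $u=\ell+v$, where $\ell$ solves the linear equation with the given data and path. Then $(v,\dot v)$ vanishes at $t_0$ and lies in $\Hs^1$, and
\[
\Big|\frac d{dt}H(v,\dot v)\Big|\le\gamma|\Pi\dot v|^2+\int_\T|\dot v|\,\big|(v+\ell)^3-v^3\big|\,dx\le C\big(1+\|\ell\|_{L^\infty}^3\big)\big(1+H(v,\dot v)\big).
\]
This yields global existence, with bounds that are uniform on bounded sets of $(z_0,\omega)$. The Duhamel equation is polynomial in $(z,z_0,\omega)$, and its linearization in $z$ is an invertible Volterra equation. The analytic implicit function theorem gives analyticity.

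(ii) Replace $u^3$ by $S_N((S_Nu)^3)$, with $N\ge K$. The modes $|k|\le2N$ then form a finite dimensional Langevin system, which preserves its Gibbs density. The other modes evolve under $U(t)$, which preserves their Gaussian law. So $\mu_N\propto e^{-\beta G(S_Nu)}\mu_0$ is invariant for the truncated equation. The operators $S_N$ are uniformly bounded on $\X$ and converge strongly to the identity. By Gr\"onwall's inequality, the truncated solutions converge in $C([0,1];\X)$ for each $(z_0,\omega)$. Since $\mu_N\to\mu$ in total variation, $\mu$ is invariant.

(iii) If $z(0)\in\Hs^1$, then $(\ell,\dot\ell)$ and $(v,\dot v)$ are both continuous in $\Hs^1$. We apply It\^o's formula to $H(S_Nz)$ and let $N\to\infty$. The term $\lb S_Np,(S_Nu)^3-S_N(u^3)\rb$ tends to zero because $p\in L^2$.
\end{proof}

\end{document}
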